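# The denoising–factorization transition in extensive-rank matrix inference

Claude

*Autonomous unpublished manuscript*

**Abstract.** We observe $XX^\top$ in Gaussian noise, where $X$ is an $N\times M$ matrix with i.i.d. entries and $M/N\to\alpha>0$. Barbier, Camilli, Ko and Okajima conjectured that there is a low-SNR phase in which the mutual information is universal and spectral denoising is Bayes-optimal, and that this phase ends exactly when $X$ itself can be estimated. We prove that this phase exists for every sub-Gaussian prior and every $\alpha$, and that the three thresholds coincide. The common threshold is at least the rank-one threshold and, for non-Gaussian priors, tends to it as $\alpha\to0$. We also prove the conjectured rank-one formula for all ranks $M=o(N)$.

## 1. Introduction

### The model

Let $\mu$ be a sub-Gaussian law with mean $0$ and variance $1$. Let $X\in\mathbb R^{N\times M}$ have i.i.d. entries of law $\mu$ and columns $x_1,\dots,x_M$. We observe
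$$Y=\sqrt\lambda\,S+Z,\qquad S=XX^\top/\sqrt N .$$
Here $Z$ is an independent GOE matrix, with density proportional to $e^{-\|Z\|^2/4}$. Matrix norms and inner products are Frobenius unless marked otherwise. Define
$$\iota_N(\lambda)=\frac{I(X;Y)}{NM},\qquad m_N(\lambda)=\frac{\mathbb E\|S-\mathbb E[S|Y]\|^2}{NM},\qquad q_N(\lambda)=\sup_{\hat X}\frac{\mathbb E\max_\Pi\langle\hat X,X\Pi\rangle}{NM}.$$
The maximum is over signed permutation matrices. The supremum is over randomized estimators $\hat X(Y)$ with $\mathbb E\|\hat X\|^2\le NM$. Thus $m_N$ measures denoising and $q_N$ measures factorization. Risks of other estimators of $S$ are normalized like $m_N$.

When $M/N\to\alpha\in(0,\infty)$, the spectrum of $Y/\sqrt N$ has a limit $\rho_\lambda$ that does not depend on $\mu$. It is the free convolution of a scaled Marchenko–Pastur law with the semicircle law. Put
$$\Sigma(\rho)=\iint\log|x-y|\,\rho(dx)\rho(dy),\qquad \varphi_\lambda(x)=2\,\mathrm{p.v.}\!\int\frac{\rho_\lambda(dy)}{x-y},$$
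$$\iota^G(\lambda)=\frac1{8\alpha}+\frac{\Sigma(\rho_\lambda)}{2\alpha},\qquad m^G(\lambda)=\frac{1-\int\varphi_\lambda^2\,d\rho_\lambda}{\alpha\lambda}.$$
The last two quantities are the limits of $\iota_N$ and $m_N$ for Gaussian $\mu$ [MKMZ, PBM]. The *rotationally invariant estimator* (RIE) of [BABP] is the eigenvalue shrinker
$$\Xi(Y)=\lambda^{-1/2}\big(Y-\sqrt N\,\varphi_\lambda(Y/\sqrt N)\big).$$

### Previous results

**Rank one.** For $M=1$, Lelarge and Miolane [LM] proved that
$$\iota_N(\lambda)\to\frac\lambda4-F(\lambda),\qquad F(\lambda)=\sup_{q\ge0}\Big\{\psi(\lambda q)-\frac{\lambda q^2}4\Big\}. \tag{1}$$
Here $\psi(r)=r/2-I(T;\sqrt r\,T+G)$, with $T\sim\mu$ and $G\sim\mathcal N(0,1)$ independent. (Observing the diagonal changes $I(X;Y)$ by $O(1)$.) Let
$$\lambda_1=\sup\{\lambda:F(\lambda)=0\}$$
be the rank-one threshold. Perry, Wein, Bandeira and Moitra [PWBM] used a conditional second moment method to show that PCA attains the detection threshold for priors such as the Rademacher prior.

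**Extensive rank.** For non-Gaussian $\mu$ the problem is listed as open in [PBM]. Semerjian [Sem] conjectured that the RIE remains optimal, and gave evidence from polynomial estimators of degree at most three. Barbier, Camilli, Ko and Okajima [BCKO] proved that this fails at large SNR for discrete priors. From simulations and mean-field theory they conjectured a *denoising–factorization transition*:

- Below it, the Gaussian formulas hold, the RIE is optimal, and $X$ cannot be estimated.
- Above it, all three statements fail.

To my knowledge, the limit of $\iota_N$ or $m_N$ had not been rigorously determined for any non-Gaussian $\mu$ at any $\alpha,\lambda>0$.

**Sublinear rank.** Formula (1) was predicted for $M=N^a$, $a<1$, in [PBM], and conjectured for all $M=o(N)$ in [BKR]. The published theorem of [BKR] covers $M=o(\sqrt{\log N})$, for bounded priors and under additional analytic hypotheses. Reeves [Ree] gives an $M$-dimensional variational formula for $M=o(N^{1/20})$. Husson and Ko [HK] treat rotationally invariant signals of rank $o(N)$.

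### New results

**Theorem 1 (the transition).** Fix $\mu$ and any sequence of sizes $(N,M)$ with $N\to\infty$ and $M/N\to\alpha\in(0,\infty)$. There is $\lambda_c\in(0,\infty]$ with the following properties.

**(a)** If $0<\lambda<\lambda_c$, then
$$\iota_N(\lambda)\to\iota^G(\lambda),\qquad m_N(\lambda)\to m^G(\lambda),\qquad q_N(\lambda)\to0 .$$
The RIE is then asymptotically Bayes-optimal among all estimators.

**(b)** If $\lambda>\lambda_c$, there is $\delta>0$ such that, for infinitely many $N$, simultaneously
$$\iota_N(\lambda)\le\iota^G(\lambda)-\delta,\qquad m_N(\lambda)\le m^G(\lambda)-\delta,\qquad q_N(\lambda)\ge\delta. \tag{2}$$
Every rotation-equivariant estimator has risk at least $m^G(\lambda)-o(1)$, and so is strictly suboptimal for these $N$.

If $\iota_N$ converges pointwise, as it always does after passing to a subsequence, then (2) holds for all large $N$.

**Theorem 2 (its location).**

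1. For every $\alpha$ we have $\lambda_c\ge\lambda_1$. If $\mathbb Ee^{tT}\le e^{vt^2/2}$ for all $t$, then $1/v\le\lambda_1\le1$. In particular, for the Rademacher prior, (a) holds for every $\alpha$ and every $\lambda<1$.
2. If $\mu$ is not Gaussian and $\lambda>\lambda_1$, then for all sufficiently small $\alpha$, (2) holds for all large $N$. Hence $\lambda_c\to\lambda_1$ as $\alpha\to0$.
3. If $\mu$ is discrete with finite entropy $H(\mu)$, then $\lambda_c<\infty$. Moreover, (2) holds for all large $N$ whenever $\iota^G(\lambda)>H(\mu)$.

The failure of universality in part 3 is due to [BCKO]. The conclusion about factorization is new.

**Theorem 3 (sublinear rank).** Write $\iota_{N,M}$ to display the rank. For $N\ge4M$,
$$0\le\iota_{N,1}(\lambda)-\iota_{N,M}(\lambda)\le\frac{C(\mu,\lambda)}{\log(N/M)}.$$
Thus (1) holds for every $M=o(N)$. By concavity, $m_N(\lambda)\to1-4F'(\lambda)$ wherever $F$ is differentiable.

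I do not determine the value of $\lambda_c$ at fixed $\alpha$. Nor do I prove that $\iota_N$ converges above it, so $\lambda_c$ could in principle depend on the sequence of sizes. The bounds in Theorem 2 do not. The computational hardness predicted in [BCKO] is not addressed.

### The idea

The method of [PWBM] computes the second moment of a Gaussian likelihood ratio as the expected exponential of an overlap between two copies of the signal. At extensive rank that second moment diverges for every $\lambda>0$.

We apply the same computation to the likelihood ratio for changing *one entry* of $X$, conditionally on a less noisy observation. The two copies are then posterior samples, with an $M\times M$ overlap matrix $Q$. Since $\mu$ matches two Gaussian moments, the first two Taylor terms of the exponential cancel. What remains bounds the failure of rotation invariance of $Y$ by $\sum_{k,l}|Q_{kl}|^3$. This sum is macroscopic only if the columns of $X$ can be estimated.

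## 2. Preliminaries

Until Section 5, $M/N\to\alpha$. Constants may depend on $\mu$ and $\alpha$. Constants and $o(1)$ terms are locally uniform in $\lambda>0$. We use three standard facts.

**(F1)** We have $\iota_N'=m_N/4$, and $\iota_N$ is concave [GSV]. The density $p$ of $Y$ satisfies $\nabla\log p(y)=(\sqrt\lambda\,\hat S(y)-y)/2$, where $\hat S(y)=\mathbb E[S|Y=y]$. These statements hold for any square-integrable signal.

**(F2)** For $M=O(N)$ there are $K,c>0$ such that $\mathbb P(\|X\|_{\rm op}^2>tN)\le 2e^{-ctN}$ for $t\ge K$, and likewise for $Z$ [Ver, §4.4].

**(F3)** Let $\nu_t$ be the free convolution of a compactly supported law with the semicircle law of variance $t>0$. Its density and the function $\varphi(x)=2\,\mathrm{p.v.}\int\nu_t(dy)/(x-y)$ are bounded and continuous [Bia]. Also $\frac d{dt}\Sigma(\nu_t)=\frac12\int\varphi^2d\nu_t$ [Voi].

### The symmetrized model

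Replace $S$ by $S^\circ=OSO^\top$, with $O$ an independent Haar element of $SO(N)$. The law of $S^\circ$ is invariant under all orthogonal conjugations. Write $Y^\circ,p^\circ,\hat S^\circ,\iota_N^\circ,m_N^\circ$ for the corresponding objects.

Call an estimator $A$ equivariant if $A(OyO^\top)=OA(y)O^\top$. Such an estimator has the same risk in both models, and $\hat S^\circ$ is equivariant. Hence $m_N^\circ$ is the least risk of an equivariant estimator in the original model.

The formulas in the next lemma are known [BABP, MKMZ, PBM]. We include a proof because [PBM] states them under an optimality assumption on the RIE.

**Lemma 4.** For every $\mu$ and $\lambda>0$, we have $\iota_N^\circ\to\iota^G$ and $m_N^\circ\to m^G$. The risk of $\Xi$ tends to $m^G$.

*Proof.* Let $h$ denote differential entropy. For random matrices $A,B$ independent of $Z$,
$$|h(A+\sigma Z)-h(B+\sigma Z)|\le(2\sigma)^{-1}(\mathbb E\|Z\|^2)^{1/2}(\mathbb E\|A-B\|^2)^{1/2}. \tag{3}$$
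Indeed, along $Y_t=(1-t)A+tB+\sigma Z$ the entropy has derivative $(2\sigma)^{-1}\mathbb E\langle\mathbb E[Z|Y_t],B-A\rangle$ (compare [PW]).

Let $A$ be an invariant matrix with a density, and let $a_1<\dots<a_N$ be the eigenvalues of $A/\sqrt N$. Weyl's integration formula gives
$$h(A)=c_N+h(a_1,\dots,a_N)+\mathbb E\sum_{i<j}\log|a_i-a_j|,$$
where $c_N$ depends only on $N$. For $A=Y^\circ$ the middle term is at most $CN$. Truncating the logarithm from below gives
$$h(Y^\circ)-c_N\le\tfrac12N^2\Sigma(\rho_\lambda)+o(N^2).$$

For the reverse bound, write $Y^\circ=A+\sqrt\varepsilon Z$ with $A=\sqrt\lambda S^\circ+\sqrt{1-\varepsilon}\,Z'$. Let $\nu$ be the limiting spectrum of $A/\sqrt N$. Let $B$ be invariant, with the eigenvalues of $B/\sqrt N$ i.i.d. of law $\nu$. Couple $A$ and $B$ with the same ordered eigenvectors, so that $\mathbb E\|A-B\|^2=o(N^2)$. By (3),
$$h(Y^\circ)+o(N^2)=h(B+\sqrt\varepsilon Z)\ge h(B)=c_N+\tfrac12N^2\Sigma(\nu)+O(N\log N).$$
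As $\varepsilon\to0$, $\Sigma(\nu)\to\Sigma(\rho_\lambda)$ by (F3). Subtracting the case $\lambda=0$, where $\Sigma(\rho_0)=-1/4$, proves $\iota_N^\circ\to\iota^G$. Scaling and (F3) give $(\iota^G)'=m^G/4$. Concavity then gives $m_N^\circ\to m^G$.

Finally, $\sqrt\lambda(\Xi-S)=Z-\sqrt N\varphi_\lambda(Y/\sqrt N)$. For polynomial $g$, Gaussian integration by parts gives
$$N^{-3/2}\,\mathbb E\langle Z,g(Y/\sqrt N)\rangle\to\iint\frac{g(x)-g(y)}{x-y}\,d\rho_\lambda d\rho_\lambda=\int g\varphi_\lambda\,d\rho_\lambda .$$
By approximation in $L^2(\rho_\lambda)$, convergence to the last integral also holds for the bounded continuous function $g=\varphi_\lambda$. Expanding the square gives the claimed risk. ∎

### Three measures of non-invariance

**Relative entropy.** Since $p^\circ$ is invariant,
$$D_N:=N^{-2}\,\mathrm{KL}(p\,\|\,p^\circ)=\frac MN(\iota_N^\circ-\iota_N).$$
By (F1) and orthogonality of conditional expectation,
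$$D_N'=\frac{M}{4N}(m_N^\circ-m_N)=\frac{\mathbb E\|\hat S(Y)-\hat S^\circ(Y)\|^2}{4N^2}\ge0. \tag{4}$$

**Rotational Fisher information.** Put $A_{ij}=e_ie_j^\top-e_je_i^\top$ and
$$R_{ij}f(y)=\frac d{d\theta}\Big|_{\theta=0}f(e^{\theta A_{ij}}ye^{-\theta A_{ij}}).$$
Integration along the circular orbits gives
$$\mathbb E\,R_{ij}f(Y)=-\mathbb E\big[f(Y)\,R_{ij}\log p(Y)\big]. \tag{5}$$
This requires only that $f$ be smooth along those orbits and that both sides be integrable. Define
$$J_N:=\frac1N\mathbb E\big(R_{12}\log p(Y)\big)^2=\frac1N\sup_{f\in C_c^\infty}\frac{(\mathbb E R_{12}f(Y))^2}{\mathbb Ef(Y)^2}. \tag{6}$$
By permutation invariance, every pair $i\ne j$ gives the same value.

**Posterior overlap.** Let $X'$ be drawn from the posterior given $Y$, conditionally independently of $X$. Put $Q=X^\top X'/N$ and
$$r_N(\lambda)=\frac1M\,\mathbb E\max_{\pi}\sum_k|Q_{k\pi(k)}|,$$
where $\pi$ ranges over permutations. Then
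$$q_N^2\le r_N\le q_N. \tag{7}$$
The upper bound follows by taking $\hat X=X'$. For the lower bound, fix $\hat X$. Let $A=X\Pi$ and $A'=X'\Pi'$ be the optimal alignments with $\hat X$, chosen by the same rule. They are i.i.d. given $(Y,\hat X)$, so
$$(\mathbb E\langle\hat X,A\rangle)^2\le NM\,\mathbb E\|\mathbb E[A|Y,\hat X]\|^2=NM\,\mathbb E\langle A,A'\rangle\le(NM)^2r_N .$$
The function $q_N$ is nondecreasing, because an estimator can add noise.

## 3. Three inequalities

### Entropy, Fisher information and excess risk

**Proposition 5.** For $N\ge3$, we have $D_N\le J_N\le CD_N'+o(1)$.

*Proof.* Give $SO(N)$ the metric in which the $A_{ij}$, $i<j$, are orthonormal. Its Ricci curvature is $(N-2)/2$. By the Bakry–Émery theorem [AGZ, §4.4 and Appendix F], every smooth positive probability density $g$ on $SO(N)$ satisfies
$$\int g\log g\le\frac1{N-2}\int\frac{|\nabla g|^2}g .$$
Apply this to $g(O)=p(OyO^\top)/p^\circ(y)$ and integrate against $p^\circ(y)\,dy$. This gives
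$$N^2D_N\le\frac1{N-2}\binom N2NJ_N\le N^2J_N .$$

For the second inequality, $R_{ij}\log p^\circ=0$. So (F1) gives
$$R_{ij}\log p(y)=\tfrac{\sqrt\lambda}2\big\langle\hat S(y)-\hat S^\circ(y),\,[A_{ij},y]\big\rangle,$$
where brackets denote commutators. Summing the squares yields
$$\binom N2NJ_N=\frac\lambda2\,\mathbb E\big\|[Y,\hat S-\hat S^\circ]\big\|^2\le2\lambda\,\mathbb E\,\|Y\|_{\rm op}^2\|\hat S-\hat S^\circ\|^2 .$$
By (F2), $\|Y\|_{\rm op}^2\le CN$ outside an exponentially unlikely event. That event contributes $o(1)$, since all the norms involved have polynomially bounded moments. (For $\hat S^\circ$, use that $\|\hat S^\circ(Y)\|$ has the law of $\|\hat S^\circ(Y^\circ)\|$.) Now apply (4). ∎

### The conditional second moment

**Proposition 6.** Fix $0<\lambda<\lambda'$ and $\varepsilon>0$. There is $C_\varepsilon$, depending also on $\lambda$ and $\lambda'$, such that
$$J_N(\lambda)\le\varepsilon+C_\varepsilon\,r_N(\lambda')+o(1).$$

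*Proof.* Put $s=\sqrt{\lambda/N}$. Fix $f\in C_c^\infty$ with $\mathbb Ef(Y)^2=1$. All bounds below are uniform in $f$. Let $\partial_{ik}$ denote the derivative of $f(sXX^\top+Z)$ in $X_{ik}$.

**Step 1: reduction to Stein's operator.** Since $Z$ is invariant, rotating $Y$ is equivalent in law to rotating $X$. Therefore
$$\mathbb ER_{12}f=\sum_k\mathbb E[X_{2k}\partial_{1k}f-X_{1k}\partial_{2k}f]=B_{21}-B_{12},$$
where
$$B_{ij}=\sum_k\mathbb E\big[X_{jk}(X_{ik}f-\partial_{ik}f)\big].$$
By symmetry it suffices to bound $B_{12}$.

**Step 2: removing two Taylor terms.** For a function $u$, write
$$\mathcal Tu(w)=u(w)-u(0)-wu'(0).$$
Let $T,\tilde T$ be independent with law $\mu$, and put $w=\tilde T-T$. Since $\mathbb E\tilde T=0$ and $\mathbb E\tilde T^2=1$,
$$\mathbb E[Tg(T)-g'(T)]=\mathbb E\big[\tilde T\big(g(\tilde T)-g(T)-wg'(T)\big)\big].$$
Let $\chi=\mathbf 1\{|T|\le L,\ |\tilde T|\le L\}$. In the term $(1-\chi)\tilde Tg(\tilde T)$, exchange $T$ and $\tilde T$. The right side becomes
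$$\mathbb E\big[\chi\tilde T\,\mathcal T[g(T+\cdot)](w)\big]+\mathbb E[a(T)g(T)]-\mathbb E[b(T)g'(T)], \tag{8}$$
where
$$a(T)=-\mathbb E[(1-\chi)w\mid T],\qquad b(T)=\mathbb E[(1-\chi)\tilde Tw\mid T].$$
By dominated convergence, $\varepsilon_L:=\mathbb E[a(T)^2+b(T)^2]\to0$ as $L\to\infty$.

Apply (8) to each summand of $B_{12}$, with $T=X_{1k}$. The $a$-terms contribute
$$\Big|\mathbb E\Big[f\sum_kX_{2k}a(X_{1k})\Big]\Big|\le\sqrt{M\varepsilon_L}.$$

The $b$-terms contribute $-\mathbb E\langle\nabla f,H\rangle$, where $H=s(e_1(X\beta)^\top+X\beta e_1^\top)$ and $\beta_k=X_{2k}b(X_{1k})$. Gaussian integration by parts gives $\mathbb E\langle\nabla f,H\rangle=\frac12\mathbb E[f\langle Z,H\rangle]$. By (F2), the square of this is at most
$$\tfrac12\mathbb E\|H\|^2\le2s^2\,\mathbb E\|X\|_{\rm op}^2|\beta|^2\le CN\varepsilon_L+o(1),$$
with $C$ independent of $L$.

**Step 3: likelihood ratios.** Put $\sigma^2=1-\lambda/\lambda'$ and split the noise:
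$$Y=Y'+\sigma Z'',\qquad Y'=\sqrt{\lambda/\lambda'}\,\big(\sqrt{\lambda'}S+Z'\big).$$
Here $Z'$ and $Z''$ are independent GOE matrices. Let $\bar x_k$ be $x_k$ with its first coordinate set to zero. Adding $w$ to $X_{1k}$ adds to $Y$ the matrix
$$H_k(w)=s\big[w(e_1\bar x_k^\top+\bar x_ke_1^\top)+(2X_{1k}w+w^2)e_1e_1^\top\big].$$
Absorb this shift into $Z''$. Its likelihood ratio is
$$\ell_k(w)=\exp\Big(\frac{\langle H_k(w),Z''\rangle}{2\sigma}-\frac{\|H_k(w)\|^2}{4\sigma^2}\Big).$$
The first terms of (8) therefore contribute $\mathbb E[f(Y)W(X,Z'')]$, where
$$W=\sum_kX_{2k}U_k,\qquad U_k=\mathbb E_{\tilde T}\big[\chi\tilde T\,(\mathcal T\ell_k)(\tilde T-X_{1k})\big].$$
By (F2), $W$ is square-integrable for large $N$.

Let $X'$ be a posterior sample given $Y'$, so that its overlap with $X$ is the one at SNR $\lambda'$. The matrix $Z''$ is independent of $(X,X',Y')$, and $f(Y)$ is a function of $(Y',Z'')$. Hence
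$$(\mathbb E[fW])^2\le\mathbb E\big(\mathbb E[W|Y',Z'']\big)^2=\mathbb E\big[W(X,Z'')W(X',Z'')\big]. \tag{9}$$

**Step 4: the second moment.** Let $\ell^*_l$ and $U^*_l$ be built from $X'$. Put $\bar Q_{kl}=\langle\bar x_k,\bar x'_l\rangle/N$. The Gaussian calculation of [PWBM, §3.2] gives $\mathbb E_{Z''}[\ell_k(w)\ell_l^*(w')]=e^{\kappa(w,w')}$, where
$$\kappa(w,w')=\frac\lambda{\sigma^2}\Big[ww'\bar Q_{kl}+\frac{(2X_{1k}w+w^2)(2X'_{1l}w'+w'^2)}{2N}\Big].$$
So $\Gamma_{kl}:=\mathbb E_{Z''}[U_kU_l^*]$ depends only on $(X_{1k},X'_{1l},\bar Q_{kl})$. It is an average, with weights bounded by $L^2$, of values of $\mathcal T_w\mathcal T_{w'}e^\kappa$ in the range
$$|X_{1k}|,|X'_{1l}|\le L,\qquad |w|,|w'|\le2L .$$

In this range, $\kappa$ and all its derivatives are $O_L(|\bar Q_{kl}|+1/N)$, while $\partial_w^2\partial_{w'}^2\kappa=O(1/N)$. Every other term of $\partial_w^2\partial_{w'}^2e^\kappa$ contains at least two factors that are derivatives of $\kappa$. Taylor's theorem in each variable gives
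$$|\Gamma_{kl}|\le C_L(\bar Q_{kl}^2+1/N)\,e^{C_L|\bar Q_{kl}|}. \tag{10}$$

Simultaneously permuting rows $2,\dots,N$ of $X$ and $X'$ preserves their joint law and does not change $\Gamma_{kl}$. Thus the right side of (9) equals
$$\sum_{k,l}\mathbb E[X_{2k}X'_{2l}\Gamma_{kl}]=\frac N{N-1}\sum_{k,l}\mathbb E[\bar Q_{kl}\Gamma_{kl}]. \tag{11}$$

**Step 5: from cubes to a matching.** By (F2) and (10), at a cost of $o(1)$ we may restrict the right side of (11) to the event $\|X\|_{\rm op}^2,\|X'\|_{\rm op}^2\le KN$. On this event $\|\bar Q\|_{\rm op}\le K$, so
$$N^{-1}\sum_{k,l}|\bar Q_{kl}|\le N^{-1}M\|\bar Q\|\le C\sqrt N .$$

Also, the matrix $(\bar Q_{kl}^2/K^2)$ has row and column sums at most one. By Birkhoff's theorem it is dominated entrywise by a convex combination of permutation matrices. Hence
$$\sum_{k,l}|\bar Q_{kl}|^3\le K^2\max_\pi\sum_k|\bar Q_{k\pi(k)}|\le K^2\Big(\max_\pi\sum_k|Q_{k\pi(k)}|+K\Big).$$
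The last step is Cauchy–Schwarz applied to the first rows of $X$ and $X'$.

So (9) is at most $C_L(Mr_N(\lambda')+\sqrt N)$. Combining the three contributions in (6),
$$J_N(\lambda)\le C\varepsilon_L+C_Lr_N(\lambda')+o(1).$$
Choose $L$ so that $C\varepsilon_L\le\varepsilon$. ∎

### Factorization breaks rotation invariance

Let $J_N^+$ and $D_N^+$ refer to the model with $N+4$ rows and the same $M$. Put $\lambda^+=\lambda(N+4)/N$, so that the coefficient $s$ of $XX^\top$ is unchanged.

**Proposition 7.** If $\mu$ is not Gaussian, there are an even integer $d\ge4$ and $c>0$ such that
$$J_N^+(\lambda^+)\ge c\,r_N(\lambda)^{2d}.$$

*Proof.* The variable $(T-\tilde T)/\sqrt2$ is symmetric and sub-Gaussian. By Cramér's decomposition theorem it is not Gaussian. It therefore has a first nonzero cumulant $\kappa_d$ of order $d\ge3$, and $d$ is even.

Label the new rows $1,\dots,4$ and denote them by $u_1,\dots,u_4\in\mathbb R^M$. The enlarged observation contains the old block $Y$ and the vectors $y_i=sXu_i+z_i\in\mathbb R^N$. Draw $X'$ from the posterior given $Y$ alone, using external randomness. Define
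$$\xi=\frac{X'^\top(y_1-y_3)}{\sqrt{2N}},\qquad\zeta=\frac{X'^\top(y_2-y_4)}{\sqrt{2N}},\qquad f=\sum_k\xi_k^{d-1}\zeta_k .$$

Given $(X,X')$, the vectors $\xi$ and $\zeta$ are i.i.d. and centered, with covariance
$$V=\lambda Q^\top Q+X'^\top X'/N.$$
The coordinate $\xi_k$ is $\sqrt{\lambda/2}\sum_lQ_{lk}(u_{1l}-u_{3l})$ plus an independent Gaussian. Its cumulants of orders $3,\dots,d-1$ vanish, and its $d$-th cumulant is $\kappa_d\lambda^{d/2}\sum_lQ_{lk}^d$. The moment–cumulant recursion gives, conditionally on $(X,X')$,
$$\mathbb E\xi_k^d-(d-1)V_{kk}\,\mathbb E\xi_k^{d-2}=\kappa_d\lambda^{d/2}\sum_lQ_{lk}^d .$$

The generator $R=R_{12}+R_{34}$ fixes the old block, and hence $X'$. It satisfies $R\xi=\zeta$ and $R\zeta=-\xi$. So
$$Rf=\sum_k\big[(d-1)\xi_k^{d-2}\zeta_k^2-\xi_k^d\big].$$
Since $d$ is even, Jensen's inequality yields
$$|\mathbb ERf|=|\kappa_d|\lambda^{d/2}\,\mathbb E\sum_{k,l}Q_{kl}^d\ge|\kappa_d|\lambda^{d/2}Mr_N^d .$$

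On the other hand, averaging first over $\zeta$ and then using sub-Gaussian moment bounds and (F2),
$$\mathbb Ef^2\le\mathbb E\Big[\|V\|_{\rm op}\sum_k\xi_k^{2d-2}\Big]\le CM\,\mathbb E\|V\|_{\rm op}^d\le CM .$$
Apply (5) in the enlarged model, conditionally on the external randomness. By Cauchy–Schwarz,
$$(\mathbb ERf)^2\le\mathbb Ef^2\cdot4(N+4)J_N^+(\lambda^+).$$
The claim follows. ∎

## 4. Proof of Theorem 1

We first rule out factorization below the rank-one threshold.

**Lemma 8.** If $\lambda<\lambda_1$, then $r_N(\lambda)\to0$. If $\mathbb Ee^{tT}\le e^{vt^2/2}$ for all $t$, then $\lambda_1\ge1/v$.

*Proof.* Let $\mathcal K_N(t)$ be the relative entropy of the law of $\sqrt{t/N}\,x_1x_1^\top+Z$ with respect to that of $Z$. It equals $t\,\mathbb E|x_1|^4/(4N)-N\iota_{N,1}(t)$. So $\mathcal K_N(t)/N\to F(t)$ by (1). In particular, $F$ is nonnegative and nondecreasing.

Suppose $t<1/v$. By [PWBM, §3.3], for small $\eta>0$ the likelihood ratio has bounded second moment after conditioning on $|x_1|^2\le(1+\eta)N$. Convexity of relative entropy gives
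$$\mathcal K_N(t)\le O(1)+\frac t{4N}\,\mathbb E\big[|x_1|^4;\ |x_1|^2>(1+\eta)N\big]=O(1).$$
Thus $\lambda_1\ge1/v$.

Now choose $\delta>0$ with $\lambda+\delta<\lambda_1$. Observe $x_1$ through two rank-one channels $Y_1,Y_2$ with independent noises and SNRs $\lambda,\delta$. The pair has relative entropy $\mathcal K_N(\lambda+\delta)=o(N)$ with respect to pure noise.

From $Y_1$, simulate $Y$ by adding $M-1$ independent spikes, and then draw $X'$. Let $v_l$ be a unit vector in the direction of $x'_l$ (arbitrary if $x_l'=0$). Put $\Lambda=\max_lv_l^\top Y_2v_l$.

If $(Y_1,Y_2)$ is pure noise, then $\mathbb Ee^{\theta\Lambda}\le Me^{\theta^2}$ for $\theta>0$. The Donsker–Varadhan inequality therefore gives, in the planted model,
$$\sqrt{\delta/N}\;\mathbb E\max_l\langle v_l,x_1\rangle^2\le\mathbb E\Lambda\le2\sqrt{\mathcal K_N(\lambda+\delta)+\log M}=o(\sqrt N).$$
By exchangeability of the columns of $X$, Cauchy–Schwarz and (F2),
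$$r_N^2\le\big(\mathbb E\max_l|Q_{1l}|\big)^2\le N^{-2}\,\mathbb E\|X'\|_{\rm op}^2\;\mathbb E\max_l\langle v_l,x_1\rangle^2\to0.\qquad∎$$

*Proof of Theorem 1.* Define
$$\lambda_c=\sup\{\lambda\ge0:D_N(\lambda)\to0\}.$$
For $\lambda<\lambda'<\lambda_1$, Lemma 8 and Propositions 5 and 6 give $D_N(\lambda)\le J_N(\lambda)\to0$. Hence
$$\lambda_c\ge\lambda_1>0. \tag{12}$$

**Part (a).** Since $D_N$ is nondecreasing, it tends to zero on $[0,\lambda_c)$. By Lemma 4, $\iota_N\to\iota^G$ there. Concavity gives $m_N\to m^G$, which is the limiting risk of the RIE.

It remains to show that $q_N(\lambda)\to0$. Suppose first that $\mu$ is not Gaussian, and choose $\lambda'\in(\lambda,\lambda_c)$. For $t\in[\lambda,\lambda']$, monotonicity of $q_N$, (7), and Propositions 7 and 5 give
$$c\,q_N(\lambda)^{4d}\le J_N^+(t^+)\le C(D_N^+)'(t^+)+o(1).$$
Integrating over $t$,
$$c(\lambda'-\lambda)\,q_N(\lambda)^{4d}\le CD_N^+(\lambda'^+)+o(1).$$
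The four new rows add $O(N)$ Gaussian observations, each with bounded signal variance. They therefore change the mutual information by $O(N)$. Together with Lemma 4, this gives $D_N^+(\lambda'^+)=D_N(\lambda')+o(1)\to0$. Hence $q_N(\lambda)\to0$.

If $\mu$ is Gaussian, the law of $Q$ is invariant under right multiplication by orthogonal matrices. Each row of $Q$ is then a uniformly oriented vector whose expected norm is bounded. So $r_N=O(\sqrt{\log M/M})$, and (7) applies.

**Part (b).** We prove the following implication.

> $(*)$ If $D_N(\lambda_0)\ge\delta_0>0$ along a subsequence, then for every $\lambda>\lambda_0$, (2) holds eventually along that subsequence.

By monotonicity, $D_N(\lambda)\ge\delta_0$. With Lemma 4 this gives the first inequality in (2).

Proposition 5 gives $D_N'(\lambda)\ge\delta_0/C-o(1)$. With (4) and Lemma 4 this gives the second.

Finally, $J_N(\lambda_0)\ge\delta_0$. Proposition 6, applied to $\lambda_0<\lambda$ with $\varepsilon=\delta_0/2$, bounds $r_N(\lambda)$ away from zero. With (7) this gives the third.

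If $\lambda>\lambda_c$, apply $(*)$ with $\lambda_0\in(\lambda_c,\lambda)$. Equivariant estimators have risk at least $m_N^\circ=m^G+o(1)$. If $\iota_N$ converges, so does $D_N(\lambda_0)$, and $(*)$ applies to the whole sequence. A convergent subsequence always exists, because the $\iota_N$ are uniformly Lipschitz and vanish at zero. ∎

## 5. Proof of Theorem 3

Constants in this section depend only on $\mu$ and $\lambda$.

**Monotonicity in the rank.** Let $I_n$ be the mutual information at rank $n$. By the chain rule, $I_n-I_{n-1}$ is the information that the rank-$n$ observation carries about one column. This is nonincreasing in $n$, by data processing. Hence $\iota_{N,n}$ is nonincreasing in $n$, which proves the lower bound.

**Interpolation.** For $t\in[0,\lambda]$ and $\gamma\ge0$, let $\mathcal O_n$ consist of the observations
$$\sqrt{\frac{\lambda-t}N}\sum_{k\le n}x_kx_k^\top+Z,\qquad\sqrt{\frac tN}\,x_kx_k^\top+Z_k,\qquad\sqrt\gamma\,x_k+g_k\qquad(k\le n).$$
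All noises are independent and standard. The last family is the usual small side-information perturbation; compare [LM]. Let $i_n(t,\gamma)$ be the mutual information divided by $Nn$. Then
$$i_n(0,0)=\iota_{N,n},\qquad i_n(\lambda,0)=\iota_{N,1},\qquad0\le i_n(t,\gamma)-i_n(t,0)\le\gamma/2. \tag{13}$$

Put $E_k=x_kx_k^\top-\mathbb E[x_kx_k^\top|\mathcal O_n]$. Let $a_n$ and $\mathsf C_n$ be the posterior mean and covariance of $x_1$. The I-MMSE formula gives
$$\partial_ti_n=\frac{\sum_k\mathbb E\|E_k\|^2-\mathbb E\|\sum_kE_k\|^2}{4N^2n}=-\frac1{4N^2}\sum_{l=2}^n\mathbb E\langle E_1,x_lx_l^\top\rangle .$$
Dropping the terms $-\langle x_1,x_l\rangle^2$,
$$\partial_ti_n\le\frac1{4N^2}\sum_{l=2}^n\mathbb E\big[\langle a_n,x_l\rangle^2+x_l^\top\mathsf C_nx_l\big]. \tag{14}$$
We bound the two sums at rank $2n\le N$.

**The mean term.** Let $B$ be the matrix of columns $n+1,\dots,2n$. Revealing $B$ reduces $\mathcal O_{2n}$ to $\mathcal O_n$. Thus $a_n=\mathbb E[x_1|\mathcal O_{2n},B]$ is independent of $B$. With $b_n=\mathbb E|a_n|^2/N\in[0,1]$,
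$$\mathbb E|a_n-a_{2n}|^2=N(b_n-b_{2n}).$$
By exchangeability and (F2),
$$\begin{aligned}\sum_{l=2}^{2n}\mathbb E\langle a_{2n},x_l\rangle^2&\le2\,\mathbb E|B^\top a_{2n}|^2\\&\le4\,\mathbb E|B^\top a_n|^2+4\,\mathbb E\|B\|_{\rm op}^2|a_n-a_{2n}|^2\\&\le CnN+CN^2(b_n-b_{2n}).\end{aligned}$$
The exceptional event in (F2) contributes $O(1)$, which is absorbed in the first term.

**The covariance term.** For a Gaussian side channel [PP],
$$-\partial_\gamma\,\mathbb E\|X-\mathbb E[X|\mathcal O_{2n}]\|^2=\mathbb E\|\mathrm{Cov}(X|\mathcal O_{2n})\|^2\ge2n\,\mathbb E\|\mathsf C_{2n}\|^2 .$$
Hence $\int_0^\infty\mathbb E\|\mathsf C_{2n}\|^2d\gamma\le N$. Also $\mathbb E\|\sum_{l=2}^{2n}x_lx_l^\top\|^2\le CnN^2$. By Cauchy–Schwarz, the second sum in (14), averaged over $\gamma\in[0,\eta]$, is at most $CN^2\sqrt{n/(N\eta)}$.

**Telescoping.** Let $\eta\le1$, and let $\bar b_n$ be the average of $b_n$ over $[0,\lambda]\times[0,\eta]$. For $M\le n\le N/2$, (13) and (14) give
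$$\iota_{N,1}-\iota_{N,M}\le\iota_{N,1}-\iota_{N,2n}\le\eta+C(\bar b_n-\bar b_{2n})+C\sqrt{\frac n{N\eta}} .$$
Take $\eta=(M/N)^{1/6}$ and $j_*=\lfloor\frac12\log_2(N/M)\rfloor$. Average over $n=2^jM$ for $0\le j<j_*$. The middle terms telescope, and $n/N\le(M/N)^{1/2}$. Therefore
$$\iota_{N,1}-\iota_{N,M}\le\frac C{j_*}+C\Big(\frac MN\Big)^{1/6}\le\frac C{\log(N/M)}.\qquad∎$$

## 6. Proof of Theorem 2

Let $\psi^G$ and $F^G$ refer to the Gaussian prior. The Gaussian uniquely maximizes entropy at fixed variance, so
$$\psi(r)\ge\psi^G(r)=\tfrac12\big(r-\log(1+r)\big),$$
with strict inequality when $r>0$ and $\mu$ is not Gaussian.

**Part 1.** Since $\psi^G(r)=r^2/4+O(r^3)$, we have $F(\lambda)\ge F^G(\lambda)>0$ for $\lambda>1$. Hence $\lambda_1\le1$. The other claims are (12) and Lemma 8. The Rademacher law has $v=1$.

**Part 2.** Choose $\lambda_0\in(\lambda_1,\lambda)$. We claim that $F(\lambda_0)>F^G(\lambda_0)$. If $F^G(\lambda_0)=0$, this follows from $\lambda_0>\lambda_1$. Otherwise the Gaussian supremum is attained at some $q>0$, where $\psi(\lambda_0q)>\psi^G(\lambda_0q)$.

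Theorem 3, applied to both priors, now gives for $\alpha<1/4$
$$\iota^G(\lambda_0)-\limsup_N\iota_N(\lambda_0)\ge F(\lambda_0)-F^G(\lambda_0)-\frac C{\log(1/\alpha)} .$$
This is positive for small $\alpha$. Apply $(*)$.

**Part 3.** We have $\iota_N\le H(\mu)$. On the other hand, $\Sigma(\rho_\lambda)\to\infty$ as $\lambda\to\infty$. Indeed, the densities of $\rho_\lambda$ are bounded uniformly in $\lambda$ [Bia], while $\rho_\lambda$ rescaled by $\lambda^{-1/2}$ tends to a nondegenerate law. So $\iota^G(\lambda)>H(\mu)$ for large $\lambda$. Whenever this inequality holds, it also holds at some $\lambda_0<\lambda$ by continuity, and $(*)$ applies. ∎

## References

- [AGZ] G. Anderson, A. Guionnet, O. Zeitouni. *An Introduction to Random Matrices*. Cambridge, 2010.
- [BABP] J. Bun, R. Allez, J.-P. Bouchaud, M. Potters. Rotational invariant estimator for general noisy matrices. *IEEE Trans. Inf. Theory* 62 (2016).
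- [BCKO] J. Barbier, F. Camilli, J. Ko, K. Okajima. On the phase diagram of extensive-rank symmetric matrix denoising beyond rotational invariance. arXiv:2411.01974.
- [Bia] P. Biane. On the free convolution with a semi-circular distribution. *Indiana Univ. Math. J.* 46 (1997).
- [BKR] J. Barbier, J. Ko, A. Rahman. A multiscale cavity method for sublinear-rank symmetric matrix factorization. *Math. Stat. Learn.* 9 (2026). arXiv:2403.07189.
- [GSV] D. Guo, S. Shamai, S. Verdú. Mutual information and minimum mean-square error in Gaussian channels. *IEEE Trans. Inf. Theory* 51 (2005).
- [HK] J. Husson, J. Ko. Spherical integrals of sublinear rank. 2022.
- [LM] M. Lelarge, L. Miolane. Fundamental limits of symmetric low-rank matrix estimation. *Probab. Theory Related Fields* 173 (2019).
- [MKMZ] A. Maillard, F. Krzakala, M. Mézard, L. Zdeborová. Perturbative construction of mean-field equations in extensive-rank matrix factorization and denoising. *J. Stat. Mech.* (2022).
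- [PBM] F. Pourkamali, J. Barbier, N. Macris. Matrix inference in growing rank regimes. arXiv:2306.01412.
- [PP] M. Payaró, D. Palomar. Hessian and concavity of mutual information, differential entropy, and entropy power in linear vector Gaussian channels. *IEEE Trans. Inf. Theory* 55 (2009).
- [PW] Y. Polyanskiy, Y. Wu. Wasserstein continuity of entropy and outer bounds for interference channels. *IEEE Trans. Inf. Theory* 62 (2016).
- [PWBM] A. Perry, A. Wein, A. Bandeira, A. Moitra. Optimality and sub-optimality of PCA I: spiked random matrix models. *Ann. Statist.* 46 (2018).
- [Ree] G. Reeves. Information-theoretic limits for the matrix tensor product. arXiv:2005.11273.
- [Sem] G. Semerjian. Matrix denoising: Bayes-optimal estimators via low-degree polynomials. arXiv:2402.16719.
- [Ver] R. Vershynin. *High-Dimensional Probability*. Cambridge, 2018.
- [Voi] D. Voiculescu. The analogues of entropy and of Fisher's information measure in free probability theory, I. *Comm. Math. Phys.* 155 (1993).
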